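\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\h}{{\rm h}}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\eqdefa}{\overset{\rm def}{=}}
\newtheorem{Def}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
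\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Global current-vortex sheets in three dimensions]{On the global existence of current-vortex sheets in three-dimensional ideal MHD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the global existence of current-vortex sheets and of free surfaces for the 3-D ideal incompressible MHD equations. The data are small, localized, tangentially analytic perturbations of an equilibrium with a unidirectional magnetic field and constant Alfv\'en speed. There is no dissipation and no surface tension, and the Syrovatskij stability condition is allowed to fail. We then justify the limit from thin smooth layers to a sheet, uniformly for all times. Finally we show that, unlike in two dimensions, the problem is ill-posed in Sobolev spaces arbitrarily close to the equilibrium.
\end{abstract}
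\maketitle

\section{Introduction}\label{sect1}

The subject of this paper is the long time behavior of a current-vortex sheet. This is a surface in an inviscid, perfectly conducting fluid across which the tangential velocity and magnetic field jump. It is the usual model for the magnetopause and for the boundaries of magnetic structures in the solar corona. Without a magnetic field, such a surface is destroyed by the Kelvin--Helmholtz instability. A strong field stabilizes the surface waves that bend its lines. In two dimensions these are all the surface waves, but in three dimensions the waves transverse to the field remain unstable. We show that the sheet nevertheless exists for all time when the perturbation is small, localized and analytic.

\smallskip

We write the points of $\R^3$ as $(x,x_3)$ with $x=(x_1,x_2)$. The density $\varrho$, the velocity $u$, the magnetic field $B$ and the total pressure $P$ solve
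\begin{equation}\label{MHD}
\left\{\begin{array}{l}
\p_t\varrho+\dive(\varrho u)=0,\qquad \dive u=\dive B=0,\\
\p_t(\varrho u)+\dive(\varrho u\otimes u-B\otimes B)+\na P=0,\\
\p_tB+\dive(u\otimes B-B\otimes u)=0.
\end{array}\right.
\end{equation}
A current-vortex sheet is a solution which is regular on each side of a surface $\Gamma(t)=\{x_3=f(t,x)\}$ and satisfies, with $N=(-\p_1f,-\p_2f,1)$,
\begin{equation}\label{jump}
\p_tf=u\cdot N\ \hbox{ and }\ B\cdot N=0\ \hbox{ on both sides of }\Gamma(t),\qquad [P]=0.
\end{equation}
In the free surface problem there is fluid on one side only, and $P=0$ on $\Gamma(t)$. We perturb the equilibria
\begin{equation}\label{equil}
\varrho=\rho(x_3),\quad u=0,\quad B=\beta(x_3)e_1,\quad P=0,\qquad\hbox{where}\quad \beta^2=\rho,\quad \Lambda^{-1}\le\rho\le\Lambda .
\end{equation}
Here $\beta$ is measurable and may change sign. The main examples are the uniform field $\beta=1$ and the plane current sheet $\beta=\sgn x_3$.

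\smallskip

For $\varrho=1$, a plane sheet between constant states $(u^1,B^1)$ and $(u^2,B^2)$ has a growing mode of wave vector $\xi$ exactly when
\begin{equation}\label{Syr}
\bigl((u^1-u^2)\cdot\xi\bigr)^2>2(B^1\cdot\xi)^2+2(B^2\cdot\xi)^2,
\end{equation}
and the growth rate is then proportional to $|\xi|$ (Syrovatskij \cite{Sy}). After the a priori estimates of \cite{CMST}, Sun, Wang and Zhang \cite{SWZ} proved local well-posedness in Sobolev spaces when the opposite strict inequality holds for all $\xi\neq0$; see also \cite{LX}. For analytic data, Pierre \cite{Pi} obtained local solutions without any stability condition, as had been done for the Euler equations in \cite{SSBF}. In the absence of an interface, global solutions near a uniform field were constructed by Bardos, Sulem and Sulem \cite{BSS}, and later in \cite{CL1,HXY,WZ}. These works rely on the separation of the two families of Alfv\'en waves. With an interface, Wang and Xin \cite{WX} obtained global solutions with the help of resistivity and surface tension. The results closest to ours are those of Cai and Lei \cite{CL2}, who constructed global current-vortex sheets for ideal MHD in two dimensions, and of Cai \cite{Cai} on the two-dimensional plasma-vacuum problem. To our knowledge, no corresponding result was known in three dimensions. The obstacle can be read from \eqref{Syr}: for the equilibria \eqref{equil} the right-hand side vanishes at $\xi=e_2$, so that an arbitrarily small velocity jump is violently unstable.

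\smallskip

The aim of this paper is to solve the three-dimensional problem. We use the semi-Lagrangian coordinates familiar from hydrostatic flows (see \cite{Br}). Let $I$ be any open interval and $\cS\eqdefa\R^2\times I$. Each finite endpoint of $I$ is declared rigid or free, and we denote by $\Sigma_{\rm r}$ and $\Sigma_{\rm f}$ the corresponding parts of $\p\cS$. The fluid occupies the image of $\cS$ under
$$
\Phi(t,x,y)=\bigl(x,y+\eta(t,x,y)\bigr),\qquad J\eqdefa1+\p_y\eta,
$$
and we ask that every surface $y={\rm const}$ move with the fluid and be tangent to $B$. We set
\begin{equation}\label{change}
\begin{gathered}
\varrho\circ\Phi=\rho(y),\qquad u\circ\Phi=\frac{w^++w^-}2,\qquad B\circ\Phi=\beta(y)\Bigl(e_1+\frac{w^+-w^-}2\Bigr),\\
W^\pm\eqdefa\cP w^\pm,\qquad\hbox{where}\quad \cP v\eqdefa J(D\Phi)^{-1}v=\bigl(Jv_\h,\ v_3-v_\h\cdot\na_\h\eta\bigr).
\end{gathered}
\end{equation}
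With $L_\pm\eqdefa\p_t\pm\p_1$, the problem becomes
\begin{equation}\label{sys}
\left\{\begin{array}{l}
L_\mp w^\pm+w^\mp_\h\cdot\na_\h w^\pm+\rho^{-1}(D\Phi)^{-T}\na p=0\quad\hbox{in }\ ]0,\infty[\times\cS,\\
L_\pm\eta=W_3^\pm,\qquad \dive W^\pm=0,\\
\eta=W_3^\pm=0\ \hbox{ on }\Sigma_{\rm r},\qquad p=0\ \hbox{ on }\Sigma_{\rm f},\\
(\eta,W^\pm)|_{t=0}=(\eta_0,W_0^\pm).
\end{array}\right.
\end{equation}
We call the data admissible if $\eta_0$ is Lipschitz, $W_0^\pm$ are bounded, and
\begin{equation}\label{comp}
\dive W_0^\pm=0,\qquad W_{0,3}^+-W_{0,3}^-=2\p_1\eta_0,\qquad \eta_0=W^\pm_{0,3}=0\ \hbox{ on }\Sigma_{\rm r}.
\end{equation}
We fix $\delta\in\,]0,\frac14[$ and introduce the weights
\begin{equation}\label{weights}
\om(s)\eqdefa\jp s^{-1-\delta},\quad \om_\pm\eqdefa\om(x_1\pm t),\quad \om_0\eqdefa\om(t),\quad
\mu\eqdefa\om_0(\om_++\om_-),\quad \nu\eqdefa\jp{x_2}^{-\delta}.
\end{equation}
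For a given $a\in\,]0,1]$, the size of $\eta$ and $W=(W^+,W^-)$ at time $t$ is measured by
$$
\cE_{r,q}(t;\eta,W)\eqdefa a\|\na\eta\|_{\cA^3_{r,q}(\nu)}+\sum_\pm\|W^\pm\|_{\cA^3_{r,q}(\om_\pm\nu^2)} .
$$
The norms are defined in Section \ref{sect2}. They express analyticity in $x$ with radius $r$, and membership in $L^q$ with respect to $y$. We omit $q$ when $q=\infty$.

\smallskip

We now come to the main results.

\smallskip

The first one is the global well-posedness of \eqref{sys}. No regularity in $y$ is required of $\rho$, $J$ or $W_\h^\pm$, so the data may contain any number of sheets.

\begin{thm}\label{thm1}
There are $c_0,C>0$, depending only on $\delta$ and $\Lambda$, with the following property. Let $0<a\le1$ and let $(\eta_0,W_0)$ be admissible data such that
\begin{equation}\label{small}
\e\eqdefa\cE_a(0;\eta_0,W_0)\le c_0a .
\end{equation}
Then \eqref{sys} has a unique global analytic solution in the sense of Definition \ref{def3}, and \eqref{change} defines a weak solution of \eqref{MHD}. For all $t\geq0$,
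\begin{equation}\label{main}
\cE_{a/2}\bigl(t;\eta(t),W(t)\bigr)\le C\e,\qquad \|\na p(t)\|_{\cA^2_{a/2}(\mu\nu^3)}\le Ca^{-1}\e^2 .
\end{equation}
Moreover, the solution scatters to free Alfv\'en waves: there are $W^\pm_\infty$ such that
\begin{equation}\label{scat}
\bigl\|W^\pm(t,x\mp te_1,y)-W^\pm_\infty(x,y)\bigr\|_{\cA^2_{a/2}(\nu^3)}\le Ca^{-1}\e^2\jp t^{-\delta}.
\end{equation}
\end{thm}

The second result gives classical current-vortex sheets in the original variables. Let $I$ be $\R$, or $]-1,1[$ with rigid ends, and put $I_1=I\cap\{y>0\}$ and $I_2=I\cap\{y<0\}$. Let $\beta$ be a constant $\beta_\iota\ne0$ on $I_\iota$, so that the fluid $\iota\in\{1,2\}$ has density $\beta_\iota^2$. We denote
$$
\cU_\iota(a)\eqdefa\bigl\{(x,x_3)\in\C^3:\ |{\rm Im}\,x_1|<a,\ |{\rm Im}\,x_2|<a,\ {\rm dist}(x_3,I_\iota)<a\bigr\}.
$$

\begin{thm}\label{thm2}
Let $0<a\le1$. Let $f_0(x)$, $u_0^\iota$ and $B_0^\iota$ be holomorphic in $\cU_\iota(a)$ and real at real points, with
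\begin{equation}\label{small2}
|f_0|+|u_0^\iota|+|B_0^\iota-\beta_\iota e_1|\le\e\jp{{\rm Re}\,x_1}^{-1-\delta}\jp{{\rm Re}\,x_2}^{-2\delta}\quad\hbox{in }\ \cU_\iota(a).
\end{equation}
Assume that $u_0^\iota$ and $B_0^\iota$ are divergence free and tangent to the rigid walls, and that $u_0^1\cdot N=u_0^2\cdot N$ and $B_0^\iota\cdot N=0$ on $\{x_3=f_0\}$. If $\e$ is small enough in terms of $a,\delta,\beta_1,\beta_2$, then \eqref{MHD}--\eqref{jump} has a global solution with these data. The function $f$ is $C^\infty$, $(u,B,P)$ is $C^\infty$ up to $\Gamma(t)$ on each side, and
$$
|f|+|\na_\h f|\le C'\e,\qquad \bigl|u\pm(\beta_\iota^{-1}B-e_1)\bigr|\le C'\e\,\om_\pm\nu^2\quad\hbox{in the fluid }\iota,
$$
where $C'=C'(a,\delta,\beta_1,\beta_2)$. The same holds for the free surface problem obtained by removing the fluid $1$.
\end{thm}

\begin{rmk}\label{rmk1}
{\rm An example is given by
\begin{equation}\label{example}
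f_0=0,\qquad B_0=e_1,\qquad u_0=\e\,\sgn(x_3)\,(-\p_2\phi,\p_1\phi,0),\qquad \phi=x_1e^{-|x|^2}.
\end{equation}
It satisfies the instability condition \eqref{Syr} at $x=0$ for $\xi=e_2$. Note also that \eqref{MHD} is invariant under $(u,B,P)(t)\mapsto(Ku,KB,K^2P)(Kt)$. Hence, for an initially flat sheet, a velocity of any size in our class gives a global solution when $B_0=K\beta e_1$ and $K$ is large.}
\end{rmk}

The third result is a stability estimate. It justifies the sheet, for all times, as a limit of smooth layers. For the two-dimensional Euler equations such limits are known on short time intervals \cite{BP,CLS}.

\begin{thm}\label{thm3}
Let $(\eta,W)$ and $(\tilde\eta,\tilde W)$ be two solutions given by Theorem \ref{thm1} with the same $a$ and $\rho$. Then, for $q\in\{1,\infty\}$,
\begin{equation}\label{stab}
\sup_{t\ge0}\cE_{a/2,q}\bigl(t;\eta-\tilde\eta,W-\tilde W\bigr)\le C\cE_{a,q}\bigl(0;\eta_0-\tilde\eta_0,W_0-\tilde W_0\bigr).
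\end{equation}
In particular, let $I=\R$ and $\rho=\beta=1$. Suppose that $U_0=(\eta_0,W_0)$ has bounded variation in $y$, in the sense that $\cE_{a,1}(0;U_0(\cdot,\cdot+s)-U_0)\le M|s|$ for all $s$. Let $\chi\in C_c^\infty(]-1,1[)$ be nonnegative with integral $1$. Then the convolution of $U_0$ in $y$ with $\kappa^{-1}\chi(y/\kappa)$ generates a global $C^\infty$ solution $(\eta^\kappa,W^\kappa)$, and
\begin{equation}\label{layer}
\sup_{t\ge0}\cE_{a/2,1}\bigl(t;\eta^\kappa-\eta,W^\kappa-W\bigr)\le CM\kappa,\qquad \sup_{t,x,y}|\eta^\kappa-\eta|\le C(1+a^{-1}M)\kappa .
\end{equation}
\end{thm}

For the data \eqref{example} these smooth solutions have vorticity of order $\e/\kappa$. They are therefore not covered by the small data theory of \cite{BSS,CL1,HXY,WZ}.

The last result shows that the analytic norms cannot be replaced by a Sobolev norm, even locally in time. We take $I=\R$ and $\varrho=1$, and we write $v^\flat(t,x,y)=v(t,x,y+f(t,x))$.

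\begin{thm}\label{thm4}
Let $k\ge3$ be an integer and $\e>0$. There are divergence free fields $u_{0,n}$, $n\geq 1$, supported in the unit ball and smooth up to $\{x_3=0\}$ on each side, with $\|u_{0,n}\|_{H^k(x_3\neq0)}\le\e$, such that the following holds. For any $T,K>0$, there are only finitely many $n$ for which \eqref{MHD}--\eqref{jump} has a solution on $[0,T]$ with data $(f,u,B)=(0,u_{0,n},e_1)$ and
\begin{equation}\label{sob}
\sup_{0\le t\le T}\Bigl(\|f\|_{H^{k+\frac12}}+\|(u^\flat,B^\flat-e_1)\|_{H^k(y\ne0)}+\|\na P^\flat\|_{H^{k-1}(y\neq0)}\Bigr)\le K .
\end{equation}
\end{thm}

Our starting point is the global Cauchy--Kowalevskaya argument which Paicu, Zhang and Zhang \cite{PZZ}, following Chemin \cite{Ch}, applied to the hydrostatic Navier--Stokes equations. The loss of one tangential derivative is compensated by letting the radius of tangential analyticity decrease, at a rate given by the size of the solution. In \cite{PZZ} the total decrease is finite because viscosity makes the solution decay exponentially. Here the solution does not decay at all. However, each Alfv\'en wave is integrable along the characteristics of the other family. We therefore let the radius depend on $x$ as well as on $t$, so that it drops once at the passage of each wave. Its logarithm resembles Alinhac's ghost weight \cite{Al}, which was used for MHD in \cite{CL1}. The main point is then to show that the nonlocal pressure respects a variable radius, for coefficients that are only measurable in $y$. The constancy of the Alfv\'en speed in \eqref{equil} is essential to the proof, and we do not treat other equilibria.

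\medbreak
We close the introduction with some notation. We write $\jp s=(1+|s|^2)^{1/2}$, $v_\h=(v_1,v_2)$, $\na_\h=(\p_1,\p_2)$ and $\dive(v\otimes w)=\sum_j\p_j(v_jw)$. On $\cS$ we have $\na=(\na_\h,\p_y)$. Multi-indices $\al\in\N^2$ refer to the variable $x$. The notation $A\lesssim A'$ means $A\le CA'$. In Sections \ref{sect2}, \ref{sect3} and \ref{sect5} the constants depend only on $\delta$ and $\Lambda$, unless we say otherwise.

\section{Weighted analytic spaces and functional framework}\label{sect2}

Every weight $m$ used below is built from \eqref{weights} and satisfies, uniformly in $t\ge0$,
\begin{equation}\label{temp}
m(x')\lesssim\jp{x-x'}^4m(x).
\end{equation}
The separation of the waves is expressed by the following lemma.

\begin{lem}\label{lem21}
For $t\ge0$ and $x\in\R^2$,
\begin{gather}
\om_+\om_-\le\mu\lesssim\om_\pm(\om_0+\om_\mp),\label{sep}\\
\int_{\R^2}\jp z^{-2}(\mu\nu^4)(t,x-z)\,dz\lesssim(\mu\nu^3)(t,x).\label{conv}
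\end{gather}
\end{lem}

\begin{proof}
One of the numbers $|x_1\pm t|$ is at least $t$, so $\min(\om_+,\om_-)\le\om_0$. Also $|x_1\pm t|\le3\max(t,|x_1\mp t|)$, so $\min(\om_0,\om_\mp)\lesssim\om_\pm$. These two facts give \eqref{sep}. For \eqref{conv} we use $\jp z^{-2}\le\om(z_1)\jp{z_2}^{-1+\delta}$ and the one-dimensional bounds
$$
\om*\om\lesssim\om,\qquad \jp\cdot^{-1+\delta}*\jp\cdot^{-4\delta}\lesssim\jp\cdot^{-3\delta}.
$$
The second one holds because $1-\delta$ and $4\delta$ lie in $]0,1[$ and have sum $1+3\delta$.
\end{proof}

\begin{Def}\label{def1}
For a continuous map $F:\R^2\to L^\infty(I)$ and $q\in\{1,\infty\}$, we set
$$
\|F\|_{X_q(m)}\eqdefa\sup_x\frac{\|F(x)\|_{L^q(I)}}{m(x)}+\sup_{0<|x-x'|\le1}\frac{\|F(x)-F(x')\|_{L^q(I)}}{m(x)|x-x'|^{1/2}} .
$$
\end{Def}

\begin{Def}\label{def2}
A radius of size $a\in\,]0,1]$ is a smooth function $r(x)$ such that
\begin{equation}\label{radius}
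a/2\le r\le a,\qquad |\na r|+|\na^2r|\le c_*a\nu ,
\end{equation}
where $c_*\in\,]0,1]$ is fixed in the proof of Lemma \ref{lem31}. For $F\in C^\infty(\R^2;L^\infty(I))$ and $k\in\{2,3\}$, we set
$$
F_{[\al]}\eqdefa\frac{r^{|\al|}}{\al!}\p^\al F,\qquad \|F\|_{\cA^k_{r,q}(m)}\eqdefa\sup_{\al\in\N^2}(1+|\al|)^k\|F_{[\al]}\|_{X_q(m)} .
$$
\end{Def}

For $q=\infty$ these norms define Banach spaces $X(m)$ and $\cA^k_r(m)$. The norms with $q=1$ are only applied to elements of these spaces, and they may be infinite. By Fatou's lemma they are lower semicontinuous for the convergence with $q=\infty$. When $F$ depends on time, we always require that each $\p^\al F$ be continuous in $(t,x)$ with values in $L^\infty(I)$.

\begin{Def}\label{def3}
A solution of \eqref{sys} is analytic on $[0,T]$ if $\inf J>0$ and if, for some constant $\sigma>0$, the functions $\na\eta$, $W^\pm$ and $\na p$ are bounded on $[0,T]$ in $\cA^3_\sigma(\nu)$, $\cA^3_\sigma(\om_\pm\nu^2)$ and $\cA^2_\sigma(\mu\nu^3)$ respectively. A global analytic solution is one which is analytic on every $[0,T]$.
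\end{Def}

There is no smallness in this definition. Pressures with the same gradient are identified. On a bounded time interval, the weights $\om_\pm$ and $\mu$ are all equivalent to $\om(x_1)$.

\begin{lem}\label{lem22}
Let $r$ be a radius of size $a$, let $k\in\{2,3\}$, and let $\{q_1,q_2\}=\{q,\infty\}$. Then
\begin{gather}
\|FG\|_{\cA^k_{r,q}(mm')}\lesssim\|F\|_{\cA^3_{r,q_1}(m)}\|G\|_{\cA^k_{r,q_2}(m')},\label{prod}\\
\|\na_\h F\|_{\cA^2_{r,q}(m)}\lesssim a^{-1}\|F\|_{\cA^3_{r,q}(m)}.\label{der}
\end{gather}
If $r\ge3a/4$, and if $0<\sigma'<\sigma\le1$ are constants, then
\begin{equation}\label{compare}
\|F\|_{\cA^k_{a/2,q}(m)}\lesssim\|F\|_{\cA^k_{r,q}(m)},\qquad \|F\|_{\cA^3_{\sigma'}(m)}\le(\sigma-\sigma')^{-1}\|F\|_{\cA^2_\sigma(m)}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{temp}, $\|FG\|_{X_q(mm')}\lesssim\|F\|_{X_{q_1}(m)}\|G\|_{X_{q_2}(m')}$. The Leibniz rule reads $(FG)_{[\al]}=\sum_{\gamma\le\al}F_{[\gamma]}G_{[\al-\gamma]}$. If $l=\min(|\gamma|,|\al-\gamma|)$, then
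$$
(1+|\gamma|)^{-3}(1+|\al-\gamma|)^{-k}\lesssim(1+|\al|)^{-k}(1+l)^{-3}.
$$
Since $(1+|\gamma|)^{-3}$ is summable over $\N^2$, we get \eqref{prod}. The identity $(\p_jF)_{[\al]}=(\al_j+1)r^{-1}F_{[\al+e_j]}$ gives \eqref{der}. Finally, the functions $(a/2r)^n$ are bounded in $W^{1,\infty}$ uniformly in $n$ when $r\ge3a/4$, and $(1+n)(\sigma'/\sigma)^n\le\sigma/(\sigma-\sigma')$. This proves \eqref{compare}.
\end{proof}

We call a bounded vector field on $\cS$ \emph{potential} if it is the gradient of a Lipschitz function which vanishes on $\Sigma_{\rm f}$. We call a bounded field $V$ \emph{solenoidal} if $\int_\cS V\cdot\na\zeta=0$ for every Lipschitz function $\zeta$ with bounded support which vanishes on $\Sigma_{\rm f}$. This is the weak form of $\dive V=0$ and $V_3|_{\Sigma_{\rm r}}=0$. Both classes are linear spaces. They are stable under horizontal translations and under locally uniform convergence to a bounded limit. If $V$ is solenoidal and $\na_\h V$ is bounded, then $V_3$ is Lipschitz and
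\begin{equation}\label{D}
\na V_3=\cD V\eqdefa(\na_\h V_3,-\dive_\h V_\h).
\end{equation}

We shall also use the horizontal Littlewood--Paley blocks $\Delta_j=\varphi(2^{-j}|D_x|)$, $j\in\Z$, where $\varphi\in C_c^\infty(]0,\infty[)$ and $\sum_j\varphi(2^{-j}\tau)=1$ for $\tau>0$.

\section{Global well-posedness of the system \eqref{sys}}\label{sect3}

In this section we prove Theorem \ref{thm1}. We first rewrite \eqref{sys} in terms of $W$ and $g=\na\eta$. Put $D_\pm\eqdefa L_\pm+w_\h^\pm\cdot\na_\h$. The second line of \eqref{sys} and \eqref{D} imply
\begin{equation}\label{kin}
L_\pm g=\cD W^\pm,\qquad D_\pm J=-J\dive_\h w_\h^\pm,\qquad D_\pm\eta=w_3^\pm .
\end{equation}
It follows that
\begin{align*}
JD_\mp w_\h^\pm&=D_\mp W_\h^\pm+W_\h^\pm\dive_\h w_\h^\mp,\\
D_\mp w_3^\pm-g_\h\cdot D_\mp w_\h^\pm&=D_\mp W_3^\pm+w_\h^\pm\cdot\bigl(\na_\h W_3^\mp+w_\h^\mp\cdot\na_\h g_\h\bigr).
\end{align*}
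We apply $\cP$ to the first line of \eqref{sys}. Given the second line, it is equivalent to
\begin{equation}\label{Weq}
L_\mp W^\pm+Q^\pm+\rho^{-1}A\na p=0,
\end{equation}
where, with $J=1+g_3$ and $w_\h^\pm=J^{-1}W_\h^\pm$,
\begin{equation}\label{QA}
\begin{gathered}
Q_\h^\pm\eqdefa\dive_\h\bigl(J^{-1}W_\h^\mp\otimes W_\h^\pm\bigr),\qquad
A\eqdefa\begin{pmatrix}J\Id_2&-g_\h\\-g_\h^T&J^{-1}(1+|g_\h|^2)\end{pmatrix},\\
Q_3^+=Q_3^-\eqdefa w_\h^-\cdot\na_\h W_3^++w_\h^+\cdot\na_\h W_3^-+\sum_{i,j\le2}w_i^-w_j^+\p_ig_j .
\end{gathered}
\end{equation}
We use \eqref{QA} as a definition even when $g$ is not a gradient. Note that $Q^\pm$ contains no $y$ derivative and is bilinear in $(W^+,W^-)$. Note also that $Q^+-Q^-$ is horizontal and divergence free, hence solenoidal.

\begin{proof}[Proof of Theorem \ref{thm1}]
We describe the loss of analyticity by the function $\theta(t,x_1)$ given by
\begin{equation}\label{theta}
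\p_t\theta=\om_0+\om_++\om_-,\qquad\theta|_{t=0}=0,
\end{equation}
and we take the radius
$$
r(t,x)\eqdefa a\exp\bigl(-\lambda\nu(x_2)\theta(t,x_1)\bigr).
$$
If $\Theta(s)=\int_0^s\om$, then $\theta=\Theta(t)+\Theta(t+x_1)+\Theta(t-x_1)$. So $\theta$ is nonnegative, and it is bounded together with its derivatives. We fix $\lambda\in\,]0,1]$, depending only on $\delta$ and $\Lambda$, so small that $r(t)$ satisfies \eqref{radius} and $r(t)\ge3a/4$ for all $t\geq0$. Along the characteristics we have
\begin{equation}\label{Lr}
L_\mp r=-\lambda d_\mp r,\qquad\hbox{where}\quad d_\mp\eqdefa\nu L_\mp\theta=\nu(\om_0+2\om_\mp).
\end{equation}

The proof rests on three lemmas. In all of them $q\in\{1,\infty\}$. In the first two, $t\ge0$ is fixed and $r$ is any radius of size $a$.

\begin{lem}\label{lem31}
For each vector field $G\in X(\mu\nu^4)$ there is exactly one potential field $\cT G\in X(\mu\nu^3)$ such that $\rho^{-1}\cT G+G$ is solenoidal. Moreover,
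\begin{equation}\label{Test}
\|\cT G\|_{\cA^2_{r,q}(\mu\nu^3)}\lesssim\|G\|_{\cA^2_{r,q}(\mu\nu^4)} .
\end{equation}
\end{lem}

\begin{lem}\label{lem32}
There is $c_1>0$ such that the following holds. Let $\|g\|_{\cA^3_r(\nu)}\le c_1$ and $\|W^\pm\|_{\cA^3_r(\om_\pm\nu^2)}\le R$. Then there is exactly one potential field $\Pi\in\cA^2_r(\mu\nu^3)$ such that the fields
$$
\cN^\pm(g,W)\eqdefa Q^\pm+\rho^{-1}A\Pi
$$
are solenoidal, and
\begin{equation}\label{N1}
\|(\Pi,\cN^\pm)\|_{\cA^2_r(\mu\nu^3)}\lesssim a^{-1}R^2 .
\end{equation}
If $(\tilde g,\tilde W)$ satisfies the same assumptions, then
\begin{equation}\label{N2}
\|\cN^\pm-\tilde\cN^\pm\|_{\cA^2_{r,q}(\mu\nu^3)}\lesssim\frac Ra\sum_\pm\|W^\pm-\tilde W^\pm\|_{\cA^3_{r,q}(\om_\pm\nu^2)}+\frac{R^2}a\|g-\tilde g\|_{\cA^3_{r,q}(\nu)} .
\end{equation}
\end{lem}

\begin{lem}\label{lem33}
Let $L_\mp F=G$ and $F|_{t=0}=F_0$, and let $m$ be $\nu$ or $\om_\pm\nu^2$. Then
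$$
\sup_{t\geq0}\|F(t)\|_{\cA^3_{r(t),q}(m)}\lesssim\|F_0\|_{\cA^3_{a,q}(m|_{t=0})}+\sup_{t\geq0}\|G(t)\|_{\cA^2_{r(t),q}(md_\mp)} .
$$
\end{lem}

We postpone their proofs to the end of the section.

\smallskip
\noindent$\bullet$ \underline{The fixed point.}
We work in the Banach space of pairs $W$ for which
$$
\|W\|_{E_q}\eqdefa\sum_\pm\sup_{t\ge0}\|W^\pm(t)\|_{\cA^3_{r(t),q}(\om_\pm\nu^2)}
$$
is finite for $q=\infty$. Given $W$, we define first $g$ and then $\overline W$ by
\begin{equation}\label{iter}
L_+g=\cD W^+,\quad g|_{t=0}=\na\eta_0;\qquad L_\mp\overline W^\pm=-\cN^\pm(g,W),\quad\overline W^\pm|_{t=0}=W_0^\pm .
\end{equation}
Suppose that $\|W\|_{E_\infty}\le R$. Since $\om_+\nu^2\le\nu d_+$, Lemma \ref{lem33} and \eqref{der} give
\begin{equation}\label{gest}
\sup_{t\geq0}\|g(t)\|_{\cA^3_{r(t)}(\nu)}\le Ca^{-1}(\e+R).
\end{equation}
By \eqref{sep} we have $\mu\nu^3\lesssim\om_\pm\nu^2d_\mp$. So, if the right-hand side of \eqref{gest} is at most $c_1$, Lemmas \ref{lem32} and \ref{lem33} give
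$$
\|\overline W\|_{E_\infty}\le C_1\e+Ca^{-1}R^2 .
$$
We take $R=2C_1\e$. For $c_0$ small, the map $W\mapsto\overline W$ is then well defined on the ball of radius $R$ and preserves it.

Now consider two inputs $W,\tilde W$ of norm at most $2C_1c_0a$, and two sets of data satisfying \eqref{small}. Put $\cE^0_q=\cE_{a,q}(0;\eta_0-\tilde\eta_0,W_0-\tilde W_0)$. The same lemmas, with \eqref{N2} in place of \eqref{N1}, give
\begin{equation}\label{contr}
\begin{split}
a\sup_{t\geq0}\|g-\tilde g\|_{\cA^3_{r(t),q}(\nu)}&\le C\cE^0_q+C\|W-\tilde W\|_{E_q},\\
\bigl\|\overline W-\overline{\tilde W}\bigr\|_{E_q}&\le C\cE^0_q+Cc_0\|W-\tilde W\|_{E_q}.
\end{split}
\end{equation}
We choose $c_0$ so that $Cc_0\le\frac12$. With equal data and $q=\infty$, this shows that the map is a contraction. Let $W$ be its fixed point, and let $g$ and $\Pi=\na p$ be the associated fields.

\smallskip
\noindent$\bullet$ \underline{The constraints and the estimates.}
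By \eqref{iter}, $W^\pm(t)$ is a superposition of translates of $W_0^\pm$ and $\cN^\pm$, so it is solenoidal. Define $\eta$ by $L_+\eta=W_3^+$ and $\eta|_{t=0}=\eta_0$. Then $\eta$ vanishes on $\Sigma_{\rm r}$, and $\na\eta=g$ by \eqref{D}. Since $\cN_3^+=\cN_3^-$,
$$
L_+(L_-\eta-W_3^-)=L_-W_3^+-L_+W_3^-=0 .
$$
At $t=0$ we have $L_-\eta-W_3^-=W_{0,3}^+-2\p_1\eta_0-W_{0,3}^-=0$ by \eqref{comp}. Hence $L_-\eta=W_3^-$ for all $t$. As \eqref{Weq} holds by construction, we have solved \eqref{sys}.

The bounds \eqref{main} follow from \eqref{gest}, \eqref{N1} and \eqref{compare}. Decreasing $c_0$, we may assume that $J\ge\frac12$ and $\|g(t)\|_{\cA^3_{a/2}(\nu)}\le c_1/2$. The time derivative of $W^\pm(t,x\mp te_1,y)$ is a translate of $-\cN^\pm(t)$ in the direction $e_1$. Since $\mu\le2\om(t)$, its norm in $\cA^2_{a/2}(\nu^3)$ is at most $Ca^{-1}\e^2\om(t)$. This gives \eqref{scat}.

\smallskip
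\noindent$\bullet$ \underline{Return to the original variables.}
The map $(t,x,y)\mapsto(t,\Phi)$ is bi-Lipschitz. We use it to regard the unknowns as functions of $(t,x,x_3)$ as well. Put $z^\pm=\pm e_1+w^\pm$. Let $F$ be bounded together with $\p_tF$ and $\na_\h F$ in the variables $(t,x,y)$, and let $\zeta$ be a test function in the fluid domain. By the last two identities of \eqref{kin},
$$
\int F\,(\p_t+z^\pm\cdot\na)\zeta\,dx\,dx_3\,dt=\int JF\,D_\pm(\zeta\circ\Phi)\,dx\,dy\,dt=-\int J(D_\pm F)\,\zeta\circ\Phi\,dx\,dy\,dt .
$$
Thus $\p_tF+\dive(Fz^\pm)=D_\pm F$ in the sense of distributions in the fluid domain. The choices $F=1,\rho,\beta$ give the first line of \eqref{MHD}. With $P\circ\Phi=p$, the choices $F=\rho z^\mp$ and $F=\beta z^\mp$ give
$$
\p_t(\rho z^\mp)+\dive(\rho z^\pm\otimes z^\mp)=-\na P,\qquad \p_t(\beta z^\mp)+\dive(\beta z^\pm\otimes z^\mp)=-\beta^{-1}\na P .
$$
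Recall that $z^\pm=u\pm\beta^{-1}B$. The sum of the first pair of equations is the momentum equation, and the difference of the second pair is the induction equation.

\smallskip
\noindent$\bullet$ \underline{Uniqueness.}
We use the classical argument on a scale of Banach spaces (see \cite{Ni}). Let $(\tilde\eta,\tilde W,\tilde p)$ be an analytic solution on $[0,T]$ such that $(\tilde\eta,\tilde W)=(\eta,W)$ at some time $t_0<T$. In this step the constants may depend on both solutions and on $T$. By \eqref{kin} and Lemma \ref{lem22}, $\tilde g$ is Lipschitz in time with values in $\cA^3_{\sigma_0}(\nu)$ for some $\sigma_0\le a/2$. Hence $\|\tilde g(t)\|_{\cA^3_{\sigma_0}(\nu)}\le c_1$ for $t$ near $t_0$. Since $L_\mp\tilde W^\pm$ is solenoidal, \eqref{Weq} and Lemma \ref{lem32} show that $\na\tilde p=\tilde\Pi$ and $L_\mp\tilde W^\pm=-\cN^\pm(\tilde g,\tilde W)$ for such $t$.

Let $\Delta(t,\sigma)=\cE_\sigma(t;\eta-\tilde\eta,W-\tilde W)$. We integrate the equations in time at fixed $x$, and use \eqref{N2}, \eqref{der} and \eqref{compare} with constant radii. This gives
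$$
\Delta(t,\sigma')\le\frac C{\sigma-\sigma'}\int_{t_0}^t\Delta(s,\sigma)\,ds\qquad\hbox{for }\ \sigma_0/2\le\sigma'<\sigma\le\sigma_0 .
$$
After $n$ iterations with equal steps in $\sigma$, we get $\Delta(t,\sigma_0/2)\le C(Cn(t-t_0))^n/n!$. This tends to zero when $t-t_0$ is small. So $W=\tilde W$ near $t_0$, and then $\eta=\tilde\eta$ because $L_+\eta=W_3^+$. By continuation the solutions agree on $[0,T]$. Theorem \ref{thm1} is proved.
\end{proof}

It remains to establish Lemmas \ref{lem31}--\ref{lem33}.

\begin{proof}[Proof of Lemma \ref{lem31}]
We construct $\cT$ as an operator-valued Fourier multiplier. The treatment of its high frequencies is the standard one (compare \cite{Am}).

\smallskip
\noindent$\bullet$ \underline{The symbol.}
Let $\xi\in\R^2\setminus\{0\}$, $\na_\xi=(i\xi,\p_y)$ and $G\in L^\infty(I)^3$. We look for $p\in W^{1,\infty}(I)$, vanishing at the free endpoints, such that
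\begin{equation}\label{ode}
\int_I(\rho^{-1}\na_\xi p+G)\cdot\overline{\na_\xi\zeta}\,dy=0
\end{equation}
for all Lipschitz $\zeta$ with bounded support which vanish at the free endpoints.

Let $p$ be a solution in $W^{1,\infty}(I)$ or in $H^1(I)$. Fix $y_0\in I$ and put $\chi=e^{-|\xi||y-y_0|}$. By approximation we may take $\zeta=\chi p$. Since $|\chi'||p||p'|\le\frac12\chi|\na_\xi p|^2$, we obtain
$$
\int_I\chi|\na_\xi p|^2\,dy\lesssim\int_I\chi|G|^2\,dy\lesssim\ell\,\|G\|_{L^\infty}^2,\qquad\ell\eqdefa\min(|I|,|\xi|^{-1}).
$$
By \eqref{ode}, the pair $Y=(|\xi|p,\rho^{-1}p'+G_3)$ satisfies $|Y'|\lesssim|\xi|(|Y|+|G|)$. Choose an interval $I_0\subset I$ of length $\ell$ whose closure contains $y_0$. On it $\chi\ge e^{-1}$, so
$$
|Y(y_0)|\le\frac1\ell\int_{I_0}|Y|\,dy+\int_{I_0}|Y'|\,dy\lesssim\|G\|_{L^\infty}.
$$
Therefore $\|\na_\xi p\|_{L^\infty}\lesssim\|G\|_{L^\infty}$, which gives uniqueness. Existence follows from the Lax--Milgram theorem when $G\in L^2\cap L^\infty$, and by truncation and weak compactness in general.

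We set $T(\xi)G=\na_\xi p$. For $G,H\in L^2\cap L^\infty$, \eqref{ode} gives
$$
\int_I T(\xi)G\cdot\overline H\,dy=-\int_I\rho^{-1}T(\xi)G\cdot\overline{T(\xi)H}\,dy=\int_I G\cdot\overline{T(\xi)H}\,dy .
$$
By duality, $T(\xi)$ is also uniformly bounded for the $L^1$ norm.

For $\xi'$ near $\xi$ we have $\na_{\xi'}=M\na_\xi$, with the constant matrix $M=\Id+|\xi|^{-2}(\xi'-\xi,0)(\xi,0)^T$. Inserting this in \eqref{ode} gives
$$
T(\xi')=M\bigl[\Id-T(\xi)\rho^{-1}(M^TM-\Id)\bigr]^{-1}T(\xi)M^T .
$$
By the Neumann series, the right-hand side is holomorphic and bounded for complex $\xi'$ with $|\xi'-\xi|<c|\xi|$. Cauchy's inequalities yield
\begin{equation}\label{mikh}
\|\p_\xi^\gamma T(\xi)\|_{L^q\to L^q}\le C_\gamma|\xi|^{-|\gamma|}.
\end{equation}

\smallskip
\noindent$\bullet$ \underline{Existence of $\cT G$.}
Let $K_j$ be the inverse Fourier transform of $\varphi(2^{-j}|\xi|)T(\xi)$. It has mean zero, and \eqref{mikh} gives
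$$
\|\p^\gamma K_j(z)\|_{L^q\to L^q}\lesssim2^{j(2+|\gamma|)}\jp{2^jz}^{-8}\qquad\hbox{for }\ |\gamma|\le1 .
$$
Suppose that $\|G\|_{X_q(\mu\nu^4)}\le1$. By \eqref{temp}, $\|G(x-z)-G(x)\|_{L^q}\lesssim|z|^{1/2}\jp z^4(\mu\nu^4)(x)$. Hence, for $j\ge0$ and $|\gamma|\le1$,
$$
\|\p^\gamma K_j*G(x)\|_{L^q}\lesssim2^{j(|\gamma|-\frac12)}(\mu\nu^4)(x).
$$
Since $\sum_{j\ge0}\min(2^{-j/2},2^{j/2}s)\lesssim s^{1/2}$, the sum $\sum_{j\ge0}K_j*G$ is bounded in $X_q(\mu\nu^4)$. For the low frequencies we have $\sum_{j<0}\|\p^\gamma K_j(z)\|_{L^q\to L^q}\lesssim\jp z^{-2}$, and we apply \eqref{conv}. So the series $\cT G\eqdefa\sum_{j\in\Z}K_j*G$ converges locally uniformly, and
\begin{equation}\label{T0}
\|\cT G\|_{X_q(\mu\nu^3)}\lesssim\|G\|_{X_q(\mu\nu^4)} .
\end{equation}
For $v\in L^\infty(I)^3$, the field $e^{ix\cdot\xi}T(\xi)v$ is potential, and $e^{ix\cdot\xi}(\rho^{-1}T(\xi)v+v)$ is solenoidal by \eqref{ode}. By superposition, $K_j*G$ is potential and $\rho^{-1}K_j*G+\Delta_jG$ is solenoidal. Summing in $j$ shows that $\cT G$ has the required properties. The series also shows that $\cT$ commutes with $\p^\al$ and preserves continuity in $(t,x)$.

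\smallskip
\noindent$\bullet$ \underline{Uniqueness of $\cT G$.}
Let $\na p\in X(\mu\nu^3)$ be potential, with $\rho^{-1}\na p$ solenoidal. Then $p_j=\Delta_jp$ is bounded and Lipschitz, it vanishes on $\Sigma_{\rm f}$, and $\rho^{-1}\na p_j$ is solenoidal. Let $\chi=\jp{s(x,y)}^{-2}$ with $0<s\le1$. Testing with $\chi^2p_j$ gives
$$
\|\chi\na p_j\|_{L^2(\cS)}\lesssim s\|\chi p_j\|_{L^2(\cS)} .
$$
On the other hand, $p_j$ is the horizontal convolution of $\na_\h p_j$ with a Schwartz function. So $\|\chi p_j\|_{L^2}\le C_j\|\chi\na p_j\|_{L^2}$, uniformly in $s$. Taking $s$ small gives $p_j=0$. Thus $\Delta_j\na p=0$ for all $j$. Since $\na p\to0$ as $|x|\to\infty$, we conclude that $\na p=0$.

\smallskip
\noindent$\bullet$ \underline{The variable radius.}
Let $G\in\cA^2_r(\mu\nu^4)$, $\pi=\na p=\cT G$ and $V=\rho^{-1}\pi+G$. Every $\p^\al\pi=\cT\p^\al G$ belongs to $X(\mu\nu^3)$, and every $\p^\al V$ is solenoidal. For $n=|\al|\ge1$ we introduce
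\begin{align*}
\pi^\al&\eqdefa\pi_{[\al]}+\na r\sum_j(\pi_j)_{[\al-e_j]},\\
V^\al&\eqdefa V_{[\al]}+\sum_j\Bigl(\p_jr\,V_{[\al-e_j]}-\bigl(\na r\cdot V_{[\al-e_j]}\bigr)e_j\Bigr),
\end{align*}
where the sums run over the $j\in\{1,2\}$ with $\al_j\ge1$.

Since $\sum_j(\pi_j)_{[\al-e_j]}=nr^{n-1}\p^\al p/\al!$, we have $\pi^\al=\na(p_{[\al]})$. So $\pi^\al$ is potential. Next, the $j$-th term in the sum defining $V^\al$ equals
$$
\p_j\psi\,Y-(\na\psi\cdot Y)e_j,\qquad\hbox{where}\quad\psi=\frac{r^n}n,\quad Y=\frac{\p^{\al-e_j}V}{(\al-e_j)!}.
$$
As $\dive Y=0$, its divergence is $-\na\psi\cdot\p_jY=-\al_jr^{n-1}\na r\cdot\p^\al V/\al!$. The sum of these terms cancels $\dive V_{[\al]}=nr^{n-1}\na r\cdot\p^\al V/\al!$. Moreover, $V_3^\al$ is a combination of horizontal derivatives of $V_3$, so it vanishes on $\Sigma_{\rm r}$. Hence $V^\al$ is solenoidal.

The field $V^\al-\rho^{-1}\pi^\al$ is the sum of $G_{[\al]}$ and of products of $\na r$ with $G_{[\al-e_j]}$ or $\rho^{-1}\pi_{[\al-e_j]}$. By \eqref{radius}, $\|\na r\|_{X(\nu)}\lesssim c_*$. This factor $\nu$ restores the one lost in \eqref{T0}, so the field belongs to $X(\mu\nu^4)$. By uniqueness, $\pi^\al=\cT(V^\al-\rho^{-1}\pi^\al)$, and \eqref{T0} gives
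$$
\|\pi_{[\al]}\|_{X_q(\mu\nu^3)}\lesssim\|G_{[\al]}\|_{X_q(\mu\nu^4)}+c_*\sum_j\Bigl(\|G_{[\al-e_j]}\|_{X_q(\mu\nu^4)}+\|\pi_{[\al-e_j]}\|_{X_q(\mu\nu^3)}\Bigr).
$$
Therefore the numbers $b_n=(1+n)^2\max_{|\al|=n}\|\pi_{[\al]}\|_{X_q(\mu\nu^3)}$ satisfy
$$
b_n\le C\|G\|_{\cA^2_{r,q}(\mu\nu^4)}+Cc_*b_{n-1}\qquad(n\ge0,\ b_{-1}=0),
$$
with $C$ independent of $c_*$. We fix $c_*$ so that $Cc_*\le\frac12$, and \eqref{Test} follows by induction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem32}]
Since $\nu\le1$, \eqref{prod} shows that $J^{-1}-1=\sum_{n\ge1}(-g_3)^n$ converges in $\cA^3_r(\nu)$ when $c_1$ is small. Using also $J^{-1}-\tilde J^{-1}=J^{-1}\tilde J^{-1}(\tilde g_3-g_3)$, we get
$$
\|(J^{-1}-1,A-\Id)\|_{\cA^3_r(\nu)}\lesssim c_1,\qquad\|(J^{-1}-\tilde J^{-1},A-\tilde A)\|_{\cA^3_{r,q}(\nu)}\lesssim\|g-\tilde g\|_{\cA^3_{r,q}(\nu)} .
$$
Each term of $Q^\pm$ contains one component of $W^+$, one component of $W^-$, some factors $J^{-1}$ or $g_j$, and exactly one horizontal derivative. By \eqref{prod}, \eqref{der} and $\om_+\om_-\le\mu$, we obtain $\|Q^\pm\|_{\cA^2_r(\mu\nu^4)}\lesssim a^{-1}R^2$. In the same way, $\|Q^\pm-\tilde Q^\pm\|_{\cA^2_{r,q}(\mu\nu^4)}$ is bounded by the right-hand side of \eqref{N2}.

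Recall that $Q^+-Q^-$ is solenoidal. By Lemma \ref{lem31}, the conditions on $\Pi$ are therefore equivalent to
$$
\Pi=\cT Q^++\mathcal K\Pi,\qquad\hbox{where}\quad\mathcal K\Pi\eqdefa\cT\bigl(\rho^{-1}(A-\Id)\Pi\bigr).
$$
Multiplication by $A-\Id$ gains a factor $\nu$. So, for $c_1$ small, $\mathcal K$ has norm at most $\frac12$ with respect to both norms $\cA^2_{r,q}(\mu\nu^3)$. Hence $\Pi=\sum_{n\geq0}\mathcal K^n\cT Q^+$ is the only solution, and \eqref{N1} holds. Finally,
$$
\Pi-\tilde\Pi=\sum_{n\geq0}\mathcal K^n\cT\bigl(Q^+-\tilde Q^++\rho^{-1}(A-\tilde A)\tilde\Pi\bigr).
$$
Together with the preceding bounds, this gives \eqref{N2}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem33}]
Let $n=|\al|$. By \eqref{Lr}, the decrease of the radius produces a damping term:
$$
L_\mp F_{[\al]}+\lambda n\,d_\mp F_{[\al]}=G_{[\al]} .
$$
Fix $t$, and put $x_s=x\pm(t-s)e_1$, $d(s,x)=d_\mp(s,x_s)$ and $H(s,x)=\lambda n\int_s^td(s',x)\,ds'$. Then
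$$
F_{[\al]}(t,x)=e^{-H(0,x)}F_{[\al]}(0,x\pm te_1)+\int_0^te^{-H(s,x)}G_{[\al]}(s,x_s)\,ds .
$$
We have $|\na_xd|\lesssim d$, and so $|\na_xH|\lesssim H$. Thus $H(s,x')$ and $H(s,x)$ are comparable when $|x-x'|\le1$. For some $c>0$ independent of $n$, it follows that
$$
e^{-H(s,x')}+\bigl|\na_xe^{-H(s,x')}\bigr|\lesssim e^{-cH(s,x)}\qquad\hbox{if }\ |x-x'|\le1 .
$$
Since $L_\mp m=0$, we also have $m(s,x_s)=m(t,x)$. Consequently
$$
\|F_{[\al]}(t)\|_{X_q(m)}\lesssim\|F_{[\al]}(0)\|_{X_q(m|_{t=0})}+\sup_s\|G_{[\al]}(s)\|_{X_q(md_\mp)}\ \sup_x\int_0^te^{-cH(s,x)}d(s,x)\,ds .
$$
The last integral is at most $\nu\theta\lesssim1$. For $n\ge1$ it is also at most $(c\lambda n)^{-1}$, because $\p_sH=-\lambda nd$. So it is bounded by $C(1+n)^{-1}$. We multiply by $(1+n)^3$ and recall that $r(0)=a$. The lemma follows.
\end{proof}

\section{Global existence for the system \eqref{MHD}--\eqref{jump}}\label{sect4}

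In this section we deduce Theorem \ref{thm2} from Theorem \ref{thm1}. We have to construct the initial coordinates and to propagate regularity in $y$.

\begin{proof}[Proof of Theorem \ref{thm2}]
Here the constants depend on $a,\delta,\beta_1,\beta_2$. Fix $\iota$ and put $b=\beta_\iota^{-1}B_0^\iota$. For $(x,x_3)\in\cU_\iota(3a/4)$, we follow the magnetic line backwards by solving
$$
\frac d{ds}(Y_2,Y_3)=\frac{(b_2,b_3)}{b_1}(x_1+s,Y_2,Y_3)\quad\hbox{for }s\le0,\qquad(Y_2,Y_3)|_{s=0}=(x_2,x_3).
$$
By \eqref{small2} and the integrability of $\om$, the solution moves by at most $C\e\nu^2({\rm Re}\,x_2)$. So it stays in the domain of $b$, and it converges locally uniformly as $s\to-\infty$. The limit $\psi(x,x_3)$ of $Y_3$ is holomorphic and real at real points, and
$$
|\psi-x_3|\le C\e\nu^2({\rm Re}\,x_2),\qquad b\cdot\na\psi=0 .
$$
The field $b$ is tangent to the initial sheet and to the walls, and $f_0\to0$ as $x_1\to-\infty$. Hence $\psi=0$ on the sheet and $\psi=x_3$ on the walls.

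By Cauchy's inequalities and the contraction principle, the equation $\psi(x,y+\eta_0)=y$ has a unique small solution $\eta_0(x,y)$ in $\cU_\iota(a/2)$. It is holomorphic and bounded by $C\e\nu^2({\rm Re}\,x_2)$. It equals $f_0$ for $y=0$ and it vanishes on the walls. So the functions obtained for $\iota=1,2$ form one Lipschitz function $\eta_0$ on $\cS$, and the corresponding map $\Phi_0$ sends $\R^2\times I_\iota$ onto the region of the fluid $\iota$. The vector $N_0=(-\na_\h\eta_0,1)$ is parallel to $\na\psi\circ\Phi_0$, so $(b\circ\Phi_0)\cdot N_0=0$.

We set $w_0^\pm=(u_0\pm(b-e_1))\circ\Phi_0$ and $W_0^\pm=\cP w_0^\pm$. By the Piola identity, $\dive W_0^\pm=0$ on each side of $y=0$. Moreover
$$
W_{0,3}^\pm=(u_0\circ\Phi_0)\cdot N_0\pm\p_1\eta_0 ,
$$
which is continuous across $y=0$ and vanishes on the walls. Hence \eqref{comp} holds. By Cauchy's inequalities, \eqref{small} holds with $a/4$ in place of $a$ when $\e$ is small. They also show that $\na\eta_0$ and $W_0$ have bounded derivatives of all orders on each $\R^2\times I_\iota$. Theorem \ref{thm1} now provides a global solution, and its regularity comes from the next proposition.

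\begin{prop}\label{prop41}
In Theorem \ref{thm1}, suppose that $\rho$, $\na\eta_0$ and $W_0$ have bounded derivatives of all orders on $\R^2\times I'$, where $I'\subset I$ is an open interval. Then $\na\eta$, $W$ and $\na p$ have bounded derivatives of all orders on $]0,T[\times\R^2\times I'$, for every $T$.
\end{prop}

Assuming the proposition, we put $f=\eta|_{y=0}$. The solution is smooth up to $\Gamma(t)$ on each side, after the normalization $p(t,0,0)=0$. The identities $D_\pm\eta=w_3^\pm$ at $y=0$ give the first two conditions of \eqref{jump}. The third one holds because $p(t)$ is Lipschitz on $\cS$. The bounds on $\na_\h f$, $u$ and $B$ follow from \eqref{main}. The bound on $f$ follows by integrating $|L_+f|\le C\e\om_+$ along the characteristics of $L_+$.

For the free surface problem we apply the same argument to the interval $I_2$, with the endpoint $0$ declared free.
\end{proof}

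\begin{proof}[Proof of Proposition \ref{prop41}]
The constants may now depend on the solution and on $T$. Let $\cC_n$ be the algebra of functions on $]0,T[\times\R^2\times I'$ whose derivatives of any order in $(t,x)$ and of order at most $n$ in $y$ are bounded. We prove by induction that $g,W,\na p\in\cC_n$.

For a constant radius $\sigma\le a/2$, the map $(g,W)\mapsto(\Pi,\cN^\pm)$ of Lemma \ref{lem32} is built from bounded multilinear maps and Neumann series. So it is smooth from the spaces $\cA^3_\sigma$ to the space $\cA^2_\sigma$. We differentiate \eqref{iter} repeatedly in time, and decrease the radius slightly at each step by means of \eqref{compare}. This shows that $g,W,\na p$ are smooth in $t$ with values in the spaces of radius $a/4$, which settles the case $n=0$.

Assume the claim for $n$. The identities
$$
\p_yg_\h=\na_\h g_3,\qquad\p_yW_3^\pm=-\dive_\h W_\h^\pm,\qquad\p_y\na_\h p=\na_\h\p_yp
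$$
show that $g_\h$, $W_3^\pm$ and $\na_\h p$ belong to $\cC_{n+1}$. By \eqref{Weq}, the force $F=-\rho^{-1}(D\Phi)^{-T}\na p$ satisfies
$$
F_\h+F_3\,g_\h=-\rho^{-1}\na_\h p,\qquad F_3-g_\h\cdot F_\h=L_-W_3^++Q_3^+ .
$$
This linear system has determinant $1+|g_\h|^2$. In view of \eqref{QA}, $F$ is therefore a polynomial in $(w_\h^+,w_\h^-)$ with coefficients in $\cC_{n+1}$. So
\begin{equation}\label{transp}
D_\mp w_\h^\pm=F_\h(t,x,y,w_\h^+,w_\h^-)
\end{equation}
is a system of transport equations in $(t,x)$, in which $y$ is a parameter.

Let $\delta_s$ be the difference quotient in $y$ with step $s$. Let $Z_l(t)$ be the sum of the $L^\infty$ norms of $\delta_s\p^\al\p_y^nw_\h^\pm(t)$ for $|\al|\le l$, over the set where $y,y+s\in I'$. We apply $\delta_s\p^\al\p_y^n$ to \eqref{transp}. Apart from $D_\mp\delta_s\p^\al\p_y^nw_\h^\pm$, each term is a product in which exactly one factor carries $\delta_s$. That factor is either bounded uniformly in $s$ or counted in $Z_l$, and the other factors are bounded by the induction hypothesis. Integration along the characteristics gives
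$$
Z_l(t)\le C_l+C_l\int_0^tZ_l(t')\,dt',
$$
with $C_l$ independent of $s$. By Gronwall's lemma, all the functions $\p^\al\p_y^{n+1}w_\h^\pm$ are bounded. Their time derivatives are then bounded by \eqref{transp}, so $w_\h^\pm\in\cC_{n+1}$.

The same argument applied to $D_+J=-J\dive_\h w_\h^+$ gives $J\in\cC_{n+1}$. Finally, $W_\h^\pm=Jw_\h^\pm$ and $\p_yp=-\rho JF_3$ belong to $\cC_{n+1}$. This closes the induction.
\end{proof}

\section{The convergence of thin layers to a sheet}\label{sect5}

In this section we use the estimates of Section \ref{sect3} with $q=1$. A smooth layer is not close to a sheet in $L^\infty$, but it is close in $L^1$ with respect to $y$.

\begin{proof}[Proof of Theorem \ref{thm3}]
We may assume that the quantity $\cE_q^0$ in \eqref{contr} is finite. Let $W^{(n)}$ and $\tilde W^{(n)}$ be the iterates of \eqref{iter} for the two sets of data, both starting from $0$. By \eqref{contr},
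$$
\|W^{(n+1)}-\tilde W^{(n+1)}\|_{E_q}\le C\cE_q^0+\tfrac12\|W^{(n)}-\tilde W^{(n)}\|_{E_q}.
$$
So these norms are at most $2C\cE_q^0$ for all $n$. The iterates converge in $E_\infty$, and lower semicontinuity gives $\|W-\tilde W\|_{E_q}\le2C\cE_q^0$. The first line of \eqref{contr} and \eqref{compare} then yield \eqref{stab}.

Now let $I=\R$ and $\rho=\beta=1$, and let $U_0^\kappa$ be the mollified data. The conditions \eqref{comp} are linear with constant coefficients, so $U_0^\kappa$ is admissible. Mollification does not increase the norm in \eqref{small}, so Theorem \ref{thm1} applies for every $\kappa>0$. The solution is smooth by Proposition \ref{prop41} with $I'=\R$. Minkowski's inequality gives $\cE_{a,1}(0;U_0^\kappa-U_0)\le M\kappa$, and \eqref{stab} gives the first bound in \eqref{layer}.

For the second bound, put $V=W^{\kappa,+}-W^+$. By \eqref{D}, \eqref{der} and the first bound, $V_3(t,x,\cdot)$ belongs to $W^{1,1}(\R)$ and
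$$
\|V_3(t,x,\cdot)\|_{L^\infty}\le\|\dive_\h V_\h(t,x,\cdot)\|_{L^1}\lesssim a^{-1}M\kappa\,\om_+ .
$$
We have $L_+(\eta^\kappa-\eta)=V_3$ and $|\eta_0^\kappa-\eta_0|\le\kappa\|\p_y\eta_0\|_{L^\infty}\le\kappa$. Integration along the characteristics of $L_+$ finishes the proof.
\end{proof}

\section{Ill-posedness in Sobolev spaces}\label{sect6}

In this section we prove Theorem \ref{thm4}. We rescale near a point where \eqref{Syr} holds, and show that a uniform Sobolev bound would prevent the growth of the unstable modes. Freezing the coefficients in this way is a classical approach to non-hyperbolic problems (see \cite{Me}).

\begin{proof}[Proof of Theorem \ref{thm4}]
Let $\phi$ be a smooth function on $\R^3$ which equals $x_1$ near the origin. Let $\Upsilon$ be a smooth divergence free field with $\Upsilon_3(\cdot,0)\not\equiv0$. We take both supported in the unit ball $\mathbb B$, and set
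$$
u_{0,n}=\gamma\,\sgn(x_3)(-\p_2\phi,\p_1\phi,0)+\gamma\,n^{\frac32-k}\Upsilon(nx,nx_3).
$$
We fix $\gamma>0$ so small that $\|u_{0,n}\|_{H^k(x_3\ne0)}\le\e$ for all $n$. Suppose that solutions satisfying \eqref{sob} exist for infinitely many $n$. All bounds below are uniform in these $n$. We write $X=(x,y)$ and $(v,b,p)=(u^\flat,B^\flat,P^\flat)$.

\smallskip
\noindent$\bullet$ \underline{The differentiated equations.}
On each side of $y=0$, the equations for $(v,b,p)$ are obtained from the non-conservative form of \eqref{MHD} by replacing $\p_i$ with $\p_i-\p_if\,\p_y$ for $i=t,1,2$. They are linear in the first derivatives of $(v,b,p)$. Their coefficients $c$ are polynomials in $(v,b,\p_tf,\na_\h f)$, and the coefficients of $\p_tv$ and $\p_tb$ are constant.

By \eqref{jump} and \eqref{sob}, $\p_tf$ and $\na_\h f$ are bounded in $H^{k-\frac12}(\R^2)$. The Sobolev embeddings give the following bounds on each half of $\mathbb B$:
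\begin{itemize}
\item[--] $\p_2^jc$ is bounded in $L^\infty$ for $j\le k-2$, and in $L^4$ for $j=k-1$;
\item[--] $\p_2^j\na(v,b,p)$ is bounded in $L^\infty$ for $j=0$, and in $L^4$ for $j\le k-2$.
\end{itemize}
Hence, with $Z=\p_2^{k-1}$, the commutators $[Z,c]\na(v,b,p)$ are bounded in $L^\infty(]0,T[;L^4(\mathbb B))$. Similarly, \eqref{jump} gives, on both sides of $y=0$,
\begin{align*}
\p_tZf+v_\h\cdot\na_\h Zf&=Zv_3-Zv_\h\cdot\na_\h f+O(1),\\
b_\h\cdot\na_\h Zf&=Zb_3-Zb_\h\cdot\na_\h f+O(1),
\end{align*}
with remainders bounded in $L^\infty$. The equations also show that $v,b,\p_tf,\na_\h f$ are uniformly Lipschitz in $(t,X)$ on each side.

\smallskip
\noindent$\bullet$ \underline{The rescaled limit.}
For $0\le t\le nT$ we define
$$
(v_n,b_n,p_n)(t,X)=n^{-\frac12}(Zv,Zb,Zp)\Bigl(\frac tn,\frac Xn\Bigr),\qquad f_n(t,x)=n^{\frac12}(Zf)\Bigl(\frac tn,\frac xn\Bigr).
$$
Uniformly in $t$, the triple $(v_n,b_n,p_n)$ is bounded in $L^6$, its gradient is bounded in $L^2(y\neq0)$, and $(\p_tf_n,\na_\h f_n)$ is bounded in $L^4(\R^2)$. Indeed, these norms are invariant under the scaling. The function $p_n$ has no jump at $y=0$, and $f_n(0)=0$. On any bounded set, $v_n(0)=\gamma Z\Upsilon$ for $n$ large.

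We pass to a weak-$*$ limit $(\dot v,\dot b,\dot p,\dot f)$ along a subsequence. It is defined for all $t>0$, the traces on $y=0$ converge weakly as well, and
\begin{equation}\label{lin}
\|\dot f(t)\|_{L^4}\le Ct .
\end{equation}
The rescaled commutators are $O(n^{-3/4})$ in $L^\infty_t(L^4_{\rm loc})$, and the rescaled boundary remainders are $O(n^{-1/2})$. In $\{\pm y>0\}$, the rescaled coefficients converge locally uniformly to their values at $(v,b,\p_tf,\na_\h f)=(\pm\gamma e_2,e_1,0,0)$. Therefore, in the weak sense,
\begin{equation}\label{frozen}
\left\{\begin{array}{ll}
(\p_t\pm\gamma\p_2)\dot v-\p_1\dot b+\na\dot p=0,\quad\dive\dot v=\dive\dot b=0&\hbox{in }\{\pm y>0\},\\
(\p_t\pm\gamma\p_2)\dot f=\dot v_3,\quad\p_1\dot f=\dot b_3,\quad[\dot p]=0&\hbox{at }y=0^\pm,\\
\dot v|_{t=0}=\gamma Z\Upsilon,\quad\dot f|_{t=0}=0.
\end{array}\right.
\end{equation}

\smallskip
\noindent$\bullet$ \underline{The contradiction.}
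By \eqref{frozen}, $\dot p$ is harmonic on each side. Its odd part in $y$ has zero trace, lies in $L^6$ and has its gradient in $L^2$, so it vanishes. Thus $\p_y\dot p$ is odd in $y$. We add the equations for $\dot v_3$ at the heights $y$ and $-y$, and the pressure drops out. The resulting identity contains only derivatives in $(t,x)$, so we may let $y\to0$ in its weak form. With the boundary conditions of \eqref{frozen}, we obtain
$$
\p_t^2\dot f+\gamma^2\p_2^2\dot f-\p_1^2\dot f=0,\qquad\dot f|_{t=0}=0,\qquad\p_t\dot f|_{t=0}=f_1\eqdefa\gamma Z\Upsilon_3(\cdot,0).
$$
In the open cone $\{|\xi_1|<\gamma|\xi_2|\}$, the Fourier transform of $\dot f(t)$ is therefore
$$
\frac{\sinh(t\tau(\xi))}{\tau(\xi)}\,\widehat{f_1}(\xi),\qquad\tau(\xi)=(\gamma^2\xi_2^2-\xi_1^2)^{\frac12}.
$$
The function $f_1$ is nonzero and has compact support, so $\widehat{f_1}$ does not vanish identically on the cone. Take $\chi\ge0$ smooth, with compact support in the cone and with $\chi\widehat{f_1}\not\equiv0$. The scalar product of $\dot f(t)$ with the Schwartz function $\chi(D_x)f_1$ grows exponentially in $t$. This contradicts \eqref{lin} and proves Theorem \ref{thm4}.
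\end{proof}

\end{document}
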